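\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{remark}[thm]{REMARK}

\newcommand{\e}{\epsilon}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\vp}{\varphi}
\newcommand{\mA}{{\mathbb A}}
\newcommand{\mP}{{\mathbb P}}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\mS}{{\mathbb S}}
\newcommand{\mT}{{\mathbb T}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\id}{{\rm id}}
\newcommand{\whg}{\widehat{\gamma}}
\newcommand{\whh}{\widehat{h}}
\newcommand{\wtf}{\widetilde{f}}

\begin{document}

\begin{abstract}
We prove that Denjoy's theorem fails for $C^\infty$-diffeomorphisms of surfaces, and deduce that Schweitzer's counterexample to the Seifert Conjecture can be made smooth. We construct:
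(1) a $C^\infty$-diffeomorphism of the annulus which acts as a Denjoy counterexample on an invariant Jordan curve;
(2) an aperiodic $C^\infty$-plug whose minimal sets are two isolated Denjoy continua, and which is a limit both of flows without recurrence and of flows with positive entropy;
(3) a $C^\infty$-diffeomorphism of the $2$-torus which is semi-conjugate to a minimal translation and has a wandering domain.
The first of these also disproves Harrison's loxodromic mapping conjecture.
\end{abstract}

\title{Smooth Denjoy minimal sets and aperiodic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}\label{sec-intro}

An aperiodic plug is a local modification of a flow on a $3$-manifold which opens up a chosen closed orbit and creates no new one. There are two classical designs. The plug of Schweitzer \cite{Schweitzer1974} traps orbits on the suspension of a Denjoy Cantor set. Its dynamics is very simple, but it is only $C^1$. The plug of K.~Kuperberg \cite{Kuperberg1994} is $C^\infty$, and is obtained by inserting a Wilson plug into itself. Hurder and Rechtman showed in \cite{HR2016} that for generic choices its minimal set is a $2$-dimensional lamination of unstable shape. In \cite{HRchaos} they showed that such a flow is a $C^\infty$-limit of flows with two periodic orbits and no other recurrence, and also of flows with positive entropy.

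These works leave open how much of this complexity is the price of smoothness; related problems are collected in \cite{HRpersp,HRdreams}. The basic test is whether a smooth aperiodic plug can have \emph{isolated} $1$-dimensional minimal sets. By a theorem of Handel \cite{Handel1980}, such a set is modeled on a minimal set of a surface flow, so one is led back to Schweitzer's design.

The difficulty there is Denjoy's theorem \cite{Denjoy1932}, by which a $C^2$-diffeomorphism of the circle without periodic points has no wandering interval. Harrison \cite{Harrison1988,Harrison1989} got around it by embedding the circle as a fractal curve in an annulus, and obtained examples of class $C^{2+\delta}$. Herman \cite{Herman1983} found twist maps of class $C^{3-\e}$ with Denjoy dynamics on an invariant curve. Hall's example \cite{Hall1981} is $C^\infty$, but it has critical points. We know of no earlier example of such a curve for a diffeomorphism of class $C^3$, and Harrison's loxodromic mapping conjecture, recalled below, expresses the expectation that $C^3$ is a true barrier.

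We show that there is no such barrier. Let $\mT=\mR/\mZ$, and let $\mA=\mT\times\mR$ have coordinates $(\theta,y)$.

\begin{thm}\label{thm-main1}
Every $C^\infty$-neighborhood of the identity of $\mA$ contains a diffeomorphism $f$, equal to the identity for $|y|\geq 1$, with the following properties. There is a homeomorphism $H$ of $\mA$ such that, for $h=y\circ H^{-1}$ and $\G=h^{-1}(0)$:
\begin{enumerate}
\item $h\circ f=h$, so that $\G$ is an invariant Jordan curve;
\item $f|\G$ has irrational rotation number, and its minimal set is a Cantor set $K$;
\item $h$ is a $C^\infty$-submersion on $\mA\setminus K$.
\end{enumerate}
\end{thm}

A \emph{Denjoy continuum} is the suspension of the minimal Cantor set of a circle homeomorphism. An invariant set is \emph{isolated} if it is the largest invariant set in some neighborhood of itself.

\begin{thm}\label{thm-main2}
There exists a $C^\infty$-plug $(\mP,\cX)$ such that:
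\begin{enumerate}
\item $\cX$ has no closed orbit. It has exactly two minimal sets, and each is an isolated Denjoy continuum;
\item $\cX$ is a $C^\infty$-limit of vector fields all of whose orbits traverse $\mP$;
\item $\cX$ is a $C^\infty$-limit of vector fields with positive topological entropy.
\end{enumerate}
Consequently, every closed $3$-manifold carries a non-singular $C^\infty$-vector field whose minimal sets are finitely many isolated Denjoy continua.
\end{thm}

Thus smooth counterexamples to the Seifert Conjecture do not require self-insertion, and the position at the boundary of chaos found in \cite{HRchaos} is compatible with minimal sets of the simplest kind.

The loxodromic mapping conjecture (see \cite{HarrisonPugh1992}) concerns a $C^3$-diffeomorphism of the $2$-sphere whose only periodic points are a fixed source and a fixed sink. It asserts that if one orbit runs from the source to the sink, then all non-fixed orbits do.

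\begin{cor}\label{cor-lox}
There exists a $C^\infty$-diffeomorphism of $\mS^2$ whose only periodic points are a hyperbolic source and a hyperbolic sink, which has an orbit running from the source to the sink, and which has an invariant Cantor set.
\end{cor}

The same barrier appears in the Denjoy problem for the $2$-torus. McSwiggen \cite{McSwiggen1993} constructed diffeomorphisms of class $C^{3-\e}$ which are semi-conjugate to a minimal translation and have wandering domains. Norton and Sullivan \cite{NortonSullivan1996} excluded $C^3$-examples under a conformality hypothesis. Smooth diffeomorphisms which are semi-conjugate but not conjugate to a translation were found by Wang and Zhang \cite{WangZhang2018}. Theirs preserve area, and so have no wandering domain.

\begin{thm}\label{thm-main3}
There exist a $C^\infty$-diffeomorphism $f$ of $\mT^2$, a minimal translation $R_\alpha$, and a continuous map $\pi$ homotopic to the identity, such that $\pi\circ f=R_\alpha\circ\pi$ and $\pi$ is constant on a non-empty open set $U$. In particular, the iterates of $U$ are pairwise disjoint.
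\end{thm}

Both constructions are by successive approximation, in the spirit of Anosov and Katok \cite{AnosovKatok1970}, except that the approximating maps are not conjugate to rotations. Each has an open set of periodic points, and a wandering set which is fixed in advance. An arbitrarily small perturbation makes the orbits drift slowly through the periodic region, and the long passage is used to rebuild the same situation with a larger period. On a circle this cannot succeed, because the distortion of the return map is bounded. In dimension two the slow passage can produce any distortion we want.

That a map close to the identity can have an arbitrary renormalization goes back to Turaev \cite{Turaev2015}. Berger, Gourmelon and Helfter \cite{BGH2025} proved this for total renormalizations, which are the kind we need. Our Proposition~\ref{prop-transit} is a relative version of their theorem, and the strategy of approximating the target and then correcting the error is theirs. We include a complete proof of this version.

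Section~\ref{sec-plugs} recalls what we use about plugs, and Section~\ref{sec-passage} constructs the slow passages. Theorem~\ref{thm-main1} is proved in Section~\ref{sec-curve}, and Theorem~\ref{thm-main2} and Corollary~\ref{cor-lox} in Section~\ref{sec-schweitzer}. Section~\ref{sec-torus}, which can be read independently, proves Theorem~\ref{thm-main3}.

We do not prescribe the rotation numbers, and we make no claim in the real analytic category. Nor are the constructions conservative, so they do not address the conjecture of Hryniewicz and Le Calvez \cite{HLC2026} on isolated invariant sets of Hamiltonian maps.

\section{Plugs and their insertion}\label{sec-plugs}

Throughout, ``smooth'' means $C^\infty$, and $\Phi_Z^t$ denotes the flow of a vector field $Z$.

Let $D$ be a compact surface with boundary, and let $y$ be the second coordinate on $P=D\times[-2,2]$. A non-singular vector field $\cX$ on $P$ defines a \emph{plug} if:
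\begin{itemize}
\item[(P1)] $\cX=\partial_y$ near $\partial P$;
\item[(P2)] whenever $(z,-2)$ and $(z',2)$ lie on one orbit, $z=z'$;
\item[(P3)] the forward orbit of some point $(z,-2)$ stays in $P$; such a point is called \emph{trapped};
\item[(P4)] $P$ has an embedding in $\mR^3$ preserving the vertical direction.
\end{itemize}
If (P2) is not required, we have a \emph{semi-plug}. A semi-plug followed by its mirror image, with time reversed, is a plug. Condition (P4) holds when $D$ is a torus with an open disk removed, as Schweitzer observed in \cite{Schweitzer1974}.

\begin{lemma}\label{lem-insert}
Suppose that a smooth plug has finitely many minimal sets. Then every closed $3$-manifold carries a smooth non-singular vector field whose minimal sets are finitely many copies of these.
\end{lemma}

\proof
By Wilson's theorem \cite{Wilson1966}, there is a smooth non-singular vector field whose minimal sets are finitely many closed orbits. Insert copies of the plug in disjoint flow boxes, so that each closed orbit passes through a trapped point.

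Let $M$ be a minimal set of the new flow which is not contained in a plug. Then no half-orbit in $M$ stays in a plug, so $M$ contains no trapped point. Replace the part of $M$ in each plug by the vertical segments through the entry points of $M$. By (P2) this gives a compact invariant set of the old flow. It contains one of the closed orbits, and hence a trapped point, which is a contradiction.
\endproof

\section{Slow passages}\label{sec-passage}

\subsection{Transit maps}

Let $(x,y)$ be the coordinates on $\mR^2$. Set $T_\sigma(x,y)=(x+\sigma,y)$ and $B=(0,1)\times(-1,1)$. A diffeomorphism is \emph{horizontal} if it preserves each horizontal line in its domain, with its orientation.

\begin{defn}\label{def-passage}
A \emph{passage of step $\sigma>0$} is a smooth diffeomorphism $\g$ of $\mR^2$ which equals $T_\sigma$ outside a compact subset of $B$, and along each of whose orbits $x\to\pm\infty$ as $n\to\pm\infty$.
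\end{defn}

For a passage $\g$, the sequence $\g^n\circ T_\sigma^{-n}$ is locally eventually constant. Its limit is a diffeomorphism $\Theta$ with $\g\circ\Theta=\Theta\circ T_\sigma$, and $\Theta=\id$ for $x\leq 0$. For large $x$, the map $\Theta$ agrees with a diffeomorphism $\Theta_+$ which commutes with $T_\sigma$. We call $\Theta_+$ the \emph{transit map} of $\g$. An orbit which arrives from the left with position $z$ modulo $T_\sigma$ leaves on the right with position $\Theta_+(z)$ modulo $T_\sigma$.

\begin{lemma}\label{lem-integral}
If the transit map of $\g$ is horizontal, then there is a smooth diffeomorphism $\Lambda$, with compact support in $B$, such that the function $y\circ\Lambda^{-1}$ is invariant under $\g$.
\end{lemma}

\proof
For a small $c>0$ we have $\Theta^{-1}=\id$ on $\{x\leq c\}\cup\{|y|\geq 1-c\}$, and $\Theta^{-1}=\Theta_+^{-1}$ on $\{x\geq 1-c\}$. On the union of these sets $\Theta^{-1}$ is injective, preserves $y$, and is increasing in $x$. By interpolating along the horizontal lines, choose a horizontal diffeomorphism $D$ of $\mR^2$ which agrees with $\Theta^{-1}$ outside a compact subset of $B$. Set $\Lambda=\Theta\circ D$. Then $y\circ\Lambda^{-1}=y\circ\Theta^{-1}$, which is invariant under $\g$.
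\endproof

The goal of this section is the following result. It is essential that $\sigma_0$ does not depend on $\psi$.

\begin{prop}\label{prop-transit}
For every $r\geq 1$ and $\eta>0$ there exists $\sigma_0>0$ with the following property. Let $0<\sigma<\sigma_0$ and $0<\delta\leq 1/8$, and let $\psi$ be a smooth horizontal diffeomorphism of $\mR\times[-\delta,\delta]$ which commutes with $T_\sigma$. Then there is a passage $\g$ of step $\sigma$ such that:
\begin{enumerate}
\item $\|\g-\id\|_{C^r}<\eta$;
\item the transit map of $\g$ is horizontal, and equals $T_\sigma^{-n}\circ\psi$ on $\mR\times[-\delta,\delta]$ for some integer $n$.
\end{enumerate}
\end{prop}

\subsection{An approximation lemma}

We work in a plane with coordinates $(s,y)$. Let $\cD$ be the group of smooth diffeomorphisms which commute with $T_1$ and are the identity outside some strip $|y|\leq c<1/2$.

For a smooth $1$-periodic function $\vp$, set $V_\vp(s,y)=(s,y+\vp(s))$. Call a vector field \emph{elementary} if it has the form $Y(y)\partial_y$ or $Y(y)\partial_s$, with $Y$ smooth and compactly supported in $(-1/4,1/4)$. Let $\cG\subset\cD$ be the group generated by the maps
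\begin{equation}\label{eq-generators}
V_\vp^{-1}\circ\Phi_Z^1\circ V_\vp\ ,\qquad Z \text{ elementary},\quad \sup|\vp|\leq 1/16\ .
\end{equation}

\begin{lemma}\label{lem-dense}
Let $\psi$ be a smooth horizontal diffeomorphism of $\mR\times[-\delta,\delta]$ which commutes with $T_1$, where $\delta\leq 1/8$. Then $\psi$ extends to a horizontal element of $\cD$ which is a $C^\infty$-limit of elements of $\cG$.
\end{lemma}

\proof
Consider the smooth vector fields which are $1$-periodic in $s$ and supported in $|y|\leq 5/16$. Let $\mathfrak g$ be the set of those whose flows lie in the closure of $\cG$. This set is closed, and by the Lie--Trotter product formula it is a vector space. It contains the pull-backs of the elementary fields by $V_\vp$, which are
$$
Y(y+\vp)\,\partial_y \qquad\text{and}\qquad Y(y+\vp)\,(\partial_s-\vp'\,\partial_y)\ .
$$
Replace $\vp$ by $t\vp$ and differentiate at $t=0$. It follows that for all $\vp$ and $Y$, the space $\mathfrak g$ contains
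$$
\vp\, Y'\,\partial_y \qquad\text{and}\qquad \vp\, Y'\,\partial_s-\vp'\,Y\,\partial_y\ .
$$
Apply the first formula to the pair $(\vp',Y)$ and the second to $(\vp,Y')$, and add. This gives $\vp(s)Y''(y)\,\partial_s\in\mathfrak g$. By expanding in Fourier series in $s$, we conclude that $(\partial_y^2A)\,\partial_s\in\mathfrak g$ for every smooth function $A(s,y)$ which is $1$-periodic in $s$ and supported in $|y|\leq 1/5$.

The isotopy $(1-t)\id+t\psi$ is generated by a time-dependent field $a_t\,\partial_s$ on $\mR\times[-\delta,\delta]$. Extend $a_t$ smoothly, integrate it twice in $y$, and cut off the result. We obtain functions $A_t$ as above with $\partial_y^2A_t=a_t$ for $|y|\leq\delta$. The time-one map of $(\partial_y^2A_t)\,\partial_s$ is a horizontal extension of $\psi$. Approximating $A_t$ by families which are piecewise constant in $t$ shows that it lies in the closure of $\cG$.
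\endproof

\subsection{Proof of Proposition~\ref{prop-transit}}

Choose a smooth function $\chi\colon\mR^2\to[0,1]$ with compact support in $(1/4,1)\times(-1,1)$, which equals $1$ on $[1/2,3/4]\times[-1/2,1/2]$ and is independent of $y$ for $|y|\leq 1/2$. For $0<\e<\sigma$, let $\g_\e$ be the time-one map of the vector field
$$
\big(\sigma-(\sigma-\e)\chi\big)\,\partial_x\ .
$$
This is a passage with horizontal transit map. Also $\|\g_\e-\id\|_{C^r}\leq C_r\sigma$, uniformly in $\e$. Choose $\sigma_0<1/100$ with $C_r\sigma_0<\eta/2$, and fix $\sigma<\sigma_0$.

On the strip $|y|\leq 1/2$, let $s$ be the flow time from the line $x=0$. In the coordinates $(s,y)$ we have $\g_\e=T_1$. Note that $s=x/\sigma$ for $x\leq 1/4$, which we call the \emph{fast zone}, and that $ds=dx/\e$ for $1/2\leq x\leq 3/4$, which we call the \emph{slow zone}. For $x\geq 1$ we have $s=x/\sigma+n(\e)$, where $n(\e)$ is continuous and tends to infinity as $\e\to 0$. We let $\e\to0$ along values for which $n(\e)$ is an integer.

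A \emph{gate} with \emph{output} $L\in\cD$ is a map $\Xi\circ T_1\circ\Xi^{-1}$, where $\Xi$ is a diffeomorphism which is the identity far to the left and outside a strip $|y|\leq c<1/2$, and which equals $L$ far to the right. A gate differs from $T_1$ only over a bounded interval of values of $s$, its \emph{window}. Its \emph{cost} is its $C^r$-distance from $\g_\e$ in the coordinates $(x,y)$.

If $\g_\e$ is modified by several gates with well separated windows in $B$, the result is a passage. Its distance from $\g_\e$ is the largest of the costs. Its transit map is the product of the outputs, in the order in which the gates are crossed and rescaled by $x=\sigma s$, followed by the transit map of $\g_\e$.

We use three kinds of gates. In each, $\beta$ is a smooth function which passes from $0$ to $1$ over a fixed interval.

\begin{itemize}
\item[(G1)] Let $L\in\cD$ be $C^r$-close to the identity, and take $\Xi=\id+\beta(s-s_0)(L-\id)$, where $\beta$ varies on $[0,1]$. The window has length at most $4$. The cost is at most $C\sigma^{-r}\|L-\id\|_{C^r}$ in the fast zone, and at most $C\e^{-r}\|L-\id\|_{C^r}$ in the slow zone.

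\item[(G2)] Let $Y$ have compact support in $(-1/2,1/2)$. In the slow zone, take the time-one map of $\e\,\partial_x+\e t\beta'(x)Y(y)\,\partial_y$. The output is $\Phi^t_{Y\partial_y}$, and the cost is $O(\e(1+|t|))$ as long as $\e|t|\leq 1$.

\item[(G3)] In the slow zone, take $\Xi(x,y)=(x+\e\beta(x)Y(y),y)$. The output is $\Phi^1_{Y\partial_s}$, and the cost is $O(\e)$.
\end{itemize}

\begin{lemma}\label{lem-cheap}
Every element of $\cG$ is the combined output of a fixed number of gates in the slow zone, whose costs tend to zero with $\e$.
\end{lemma}

\proof
It suffices to treat a generator \eqref{eq-generators}, since the slow zone can be divided into any fixed number of intervals.

Choose functions $Y_0$ and $\kappa$ with compact support in $(-1/2,1/2)$, such that $Y_0(y)=-y$ and $\kappa(y)=1$ for $|y|\leq 7/16$. Set $\lambda=\e^{r+1}$ and $t=\log(1/\lambda)$, and define
$$
L(s,y)=(s,\ y+\lambda\vp(s)\kappa(y))\ ,\qquad \widehat V=\Phi_{Y_0\partial_y}^{-t}\circ L\circ\Phi_{Y_0\partial_y}^{t}\ .
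$$
By (G1), the maps $L^{\pm1}$ are outputs of cost $O(\e)$. By (G2), the two flow maps are outputs of cost $O(\e\log(1/\e))$. The map $\Phi_Z^1$ is an output of cost $O(\e)$, by (G2) or (G3). Thus $\widehat V^{-1}\circ\Phi_Z^1\circ\widehat V$ is the output of seven gates whose costs tend to zero.

Now $\widehat V=V_\vp$ on the strip $|y|\leq 3/8$, and this strip contains the preimage under $V_\vp$ of the support of $Z$. Hence $\widehat V^{-1}\circ\Phi_Z^1\circ\widehat V=V_\vp^{-1}\circ\Phi_Z^1\circ V_\vp$ on the whole plane.
\endproof

We can now complete the proof of the proposition. Rescale $\psi$ so that it commutes with $T_1$, and let $\overline\psi$ be its extension given by Lemma~\ref{lem-dense}. Choose $L_1\in\cG$ so close to $\overline\psi$ that $L_0=L_1^{-1}\circ\overline\psi$ is the output of a gate (G1) in the fast zone of cost less than $\eta/2$. This requirement involves $\sigma$, but not $\e$. Then choose $\e$ so small that $L_1$ is the output of gates in the slow zone of cost less than $\eta/2$.

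The resulting passage satisfies (1), and the combined output of its gates is $L_1\circ L_0=\overline\psi$. The transit map of $\g_\e$ is horizontal, and equals $T_\sigma^{-n(\e)}$ for $|y|\leq 1/2$. This gives (2). \qed

\section{Construction of the Denjoy curve}\label{sec-curve}

\subsection{Admissible pairs}

Let $v\geq 0$ be a smooth function on $\mT$ whose zero set is a non-degenerate closed arc. Let $\kappa\geq 0$ be a smooth function supported in $(-1,1)$, with $\kappa(0)=1$. Let $f_0$ be the time-one map of $\kappa(y)v(\theta)\,\partial_\theta$. Taking $v$ small, we may assume that $f_0$ is as close to the identity as we like.

Choose a non-degenerate closed arc $I\subset\mT\times\{0\}$ with $f_0(I)\cap I=\emptyset$, and let $\Sigma\subset\mA$ be the union of the vertical lines through $I$. The arc $I$ will be wandering at every stage of the construction.

\begin{defn}\label{def-admissible}
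Let $f$ and $H$ be smooth diffeomorphisms of $\mA$, and set $h=y\circ H^{-1}$ and $\G=h^{-1}(0)$. The pair $(f,H)$ is \emph{admissible of period $q$} if:
\begin{itemize}
\item[(D1)] $h\circ f=h$. Also $f=\id$ on $\{|y|\geq 1\}$, and $H=\id$ on $\Sigma\cup\{|y|\geq 1\}$;
\item[(D2)] the periodic points of $f|\G$ have period $q$, and they form $q$ disjoint closed arcs which are cyclically permuted by $f$;
\item[(D3)] $f^q$ is the identity on a neighborhood in $\mA$ of one of these points;
\item[(D4)] the iterates of $I$ are pairwise disjoint.
\end{itemize}
\end{defn}

By (D1) we have $\G\cap\Sigma=I$, so by (D4) the periodic arcs are disjoint from $\Sigma$. The pair $(f_0,\id)$ is admissible of period $1$.

\subsection{The inductive step}

\begin{prop}\label{prop-step}
Let $(f,H)$ be admissible of period $q$, and let $r\geq 1$ and $\eta>0$. Then there are an admissible pair $(f',H')$ of period $q'\geq 2q$, and a family $\cB$ of $q$ disjoint closed disks, such that:
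\begin{enumerate}
\item $\|f'-f\|_{C^r}<\eta$;
\item the disks have diameter less than $\eta$, are permuted by $f$, and consist of periodic points of $f$;
\item $H'\circ H^{-1}$ is supported in the union of the disks;
\item every orbit of $f'$ in $\G'=H'(\mT\times\{0\})$ meets each of the disks.
\end{enumerate}
\end{prop}

\proof
Use $(\vartheta,h)=H^{-1}$ as coordinates on $\mA$, and pass to the universal cover. Let $T$ be the deck transformation and $\wtf$ a lift of $f$. There is an integer $p$, prime to $q$, such that $F=\wtf^q\,T^{-p}$ fixes the lifted periodic arcs pointwise.

Call the open intervals between these arcs \emph{bridges}. The group generated by $\wtf$ and $T$ permutes the bridges transitively, and the stabilizer of a bridge is generated by $F$. Hence $F$ moves the points of all bridges in the same direction. After reversing $\vartheta$ if necessary, it moves them to the right. Let $G=\wtf^j\,T^{-i}$, with $0\leq j<q$, be the element which takes each bridge to the next one on its right. Then $F$ and $G$ are a basis of the group. For any perturbation $f'$ of $f$, we write $F'$ and $G'$ for the same words in $\wtf'$ and $T$.

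\medskip
\noindent\emph{Step 1: localization.}
By (D4), a lift $\widetilde I$ of $I$ lies in a bridge and is disjoint from $F(\widetilde I)$. Choose $\vartheta_0$ in this bridge so that $\widetilde I$ lies strictly between $\vartheta_0$ and its image under $F$. For a small $\delta>0$, let $J$ be the part of the strip $|h|\leq\delta$ between the segment $\vartheta=\vartheta_0$ and its image under $F$. Let $Z$ be the part of the strip from the left side of $J$ to the right side of $G(J)$.

The region $Z$ contains exactly one lifted periodic arc. Let $P\subset\G$ be its projection. On the line $h=0$, the sets $\wtf^l(Z)$ for $0<l<q$ meet no lift of $P$, and neither do $J$ and $G(J)$. We can therefore choose $\delta$, and a neighborhood $N\subset\{|h|<\delta\}$ of $P$, with the following properties:
\begin{itemize}
\item the first $q$ iterates of $N$ are disjoint, lie in $\{|y|<1\}$, and miss $\Sigma$;
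\item the lifts of $\overline N$ miss $J$, $G(J)$ and $\wtf^l(Z)$ for $0<l<q$;
\item only one lift of $N$ meets $Z$, and it is contained in $Z$.
\end{itemize}
If $\whg$ is close to the identity and supported in $N$, and $f'=f\circ\whg$, it follows that
\begin{equation}\label{eq-local}
F'=F\circ\whg \ \text{ on } Z\ ,\qquad G'=G \ \text{ on } J\ .
\end{equation}

By (D3), some point of $P$ has a neighborhood on which $f^q=\id$. Inside it and inside $N$, choose a small rectangle $B^+$ for the coordinates $(\vartheta,h)$, centered on $\G$, whose iterates have diameter less than $\eta$. By affine changes of $\vartheta$ and $h$ with positive slopes, identify $B^+$ with $[-2,3]\times[-2,2]$, so that it contains the rectangle $B$ of Section~\ref{sec-passage}. Set $\cB=\{f^l(\overline B)\mid 0\leq l<q\}$. Then (2) holds.

Let $\whg_0$ be a small displacement to the right along the levels of $h$ which is supported in $N$, moves every point of $P$, and equals $T_\sigma$ on $B^+$. It can be chosen to tend smoothly to the identity as $\sigma\to0$. If $\g$ is a passage of step $\sigma$, define
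$$
\whg=\g \ \text{ on } B^+\ ,\qquad \whg=\whg_0 \ \text{ elsewhere}\ ,\qquad f'=f\circ\whg\ .
$$
The chart on $B^+$ is now fixed. Hence there is $\eta'<1/10$ such that (1) holds whenever $\sigma$ is small and $\|\g-\id\|_{C^r}<\eta'$. Fix such a $\sigma$, less than the constant $\sigma_0(r,\eta')$ of Proposition~\ref{prop-transit}.

\medskip
\noindent\emph{Step 2: choice of the transit map.}
The map $F_0=F\circ\whg_0$ preserves $h$, and moves every point of $Z\cap\{h=0\}$ strictly to the right. The same is then true on $Z\cap\{|h|\leq\delta'\}$ for a small $\delta'>0$. We may assume that this strip lies in $|y|\leq 1/8$ in the chart on $B^+$.

Let $Q$ be the annulus obtained from $J\cap\{|h|\leq\delta'\}$ by identifying its two sides by $F$. Identify $Q$ with $\mT\times[-\delta',\delta']$ by a diffeomorphism preserving $h$. The arc $\widetilde I$ projects injectively to a closed arc $\overline I\subset\mT\times\{0\}$. We define two diffeomorphisms, both of which preserve the levels of $h$:
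\begin{itemize}
\item $R_0\colon Q\to Q$ follows the $F_0$-orbit of a point until it reaches $G(J)$, and then applies $G^{-1}$;
\item $E$ assigns to a point of $Q$ the position, modulo $T_\sigma$, at which its $F_0$-orbit crosses $B^+$.
\end{itemize}

Choose a smooth orientation preserving diffeomorphism $\nu$ of $\mT$ whose fixed set is a non-degenerate closed arc $\overline P$, and such that $\nu(\overline I)\cap\overline I=\emptyset$. This is possible because $\overline I$ is a proper arc. The iterates of $\overline I$ under $\nu$ are then pairwise disjoint, and $\nu$ has no periodic points outside $\overline P$. Let $\psi$ be a lift of
$$
E\circ R_0^{-1}\circ(\nu\times\id)\circ E^{-1}\ ,
$$
and let $\g$ be the passage which Proposition~\ref{prop-transit} provides for $\psi$. This defines $f'$.

By \eqref{eq-local}, the maps $F'$ and $F_0$ differ on $Z$ only in $B$, where the position of an orbit modulo $T_\sigma$ is changed by $\psi$. Thus, if we follow the $F'$-orbit of a point of $Q$ to $G(J)$ and then apply $G^{-1}$, we obtain the map
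\begin{equation}\label{eq-return}
R'=R_0\circ E^{-1}\circ\psi\circ E=\nu\times\id\ .
\end{equation}

\medskip
\noindent\emph{Step 3: the new pair is admissible.}
Let $\Lambda$ be given by Lemma~\ref{lem-integral}. Define $\widehat\Lambda=f^l\circ\Lambda\circ f^{-l}$ on $f^l(B)$ for $0\leq l<q$, and $\widehat\Lambda=\id$ elsewhere. Set $H'=\widehat\Lambda\circ H$, so that (3) holds and $h'=h\circ\widehat\Lambda^{-1}$.

Since $f^q=\id$ on $B$, the map $\widehat\Lambda$ commutes with $f$, and so $h'\circ f=h'$. The map $\whg$ also preserves $h'$. On $B^+$ this follows from Lemma~\ref{lem-integral}, and on $N\setminus B^+$ it holds because $h'=h$ at a point and at its image. This proves (D1).

Consider the lifted strip $S=\{|h'|\leq\delta'\}$. It is covered by the images of $Z\cap S$ under the powers of $G'$, and $F'$ has no fixed point in $Z\cap S$. Hence $F'$ moves the points of each level line of $S$ to the right, and $S/\langle F'\rangle=Q$. By \eqref{eq-local} and \eqref{eq-return}, the map induced by $G'$ on $Q$ is $(\nu\times\id)^{-1}$.

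A point of $\G'$ is periodic for $f'$ exactly when a lift of it is fixed by a non-trivial element $(G')^a(F')^b$. This happens exactly when its image in $Q$ is periodic for $\nu$, that is, lies in $\overline P$. Let $P'$ be a lift of $\overline P\times\{0\}$ to $S$. For some integer $m$, the element $G'(F')^m$ is the identity on $P'$, and on a neighborhood in $S$ of each interior point of $P'$. An element of the group which is not a power of this one moves $P'$ off itself. This proves (D2) and (D3).

Suppose that $(G')^a(F')^b(\widetilde I)$ meets $\widetilde I$. Then $\nu^{-a}(\overline I)$ meets $\overline I$, so $a=0$, and then $b=0$ because $\widetilde I$ injects into $Q$. This proves (D4).

Finally, every $F'$-orbit on the line $h'=0$ crosses $B$ in steps of length less than $1/10$. Hence every $f'$-orbit in $\G'$ has at least two points in each disk of $\cB$. This gives (4), and also $q'\geq 2q$.
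\endproof

\subsection{Proof of Theorem~\ref{thm-main1}}

Start with $(f_0,\id)$ and apply Proposition~\ref{prop-step} repeatedly, with $r=k+1$ and $\eta=\eta_k$. We obtain admissible pairs $(f_k,H_k)$ of period $q_k\geq 2^k$, with functions $h_k$ and curves $\G_k$. Let $\cB_k$ be the family of disks used to pass from $k$ to $k+1$.

Each $\eta_k$ is chosen after $(f_k,H_k)$ is known. If these numbers decrease fast enough, then $f_k$ converges smoothly to a diffeomorphism $f$ as close to $f_0$ as we like. By (2) and (3) of the proposition, we may also assume that $H_k$ and $H_k^{-1}$ converge uniformly. Then $H=\lim H_k$ is a homeomorphism, and $h=y\circ H^{-1}$ is invariant under $f$. This proves assertion (1). Moreover,
\begin{equation}\label{eq-product}
h=y \quad\text{on}\quad \Sigma\cup\{|y|\geq 1\}\ .
\end{equation}

By compactness, each of the following conditions on a pair $(f,H)$ is open in the uniform topology:
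\begin{itemize}
\item[(a$_k$)] $f$ has no point of period less than $q_k$ in $\G$;
\item[(b$_k$)] the forward orbit of each point of $\G$ enters the open $\eta_k$-neighborhood of each disk of $\cB_k$.
\end{itemize}
The first holds for $(f_k,H_k)$, and the second for $(f_{k+1},H_{k+1})$. We choose the later numbers $\eta_l$ so small that both persist in the limit.

By the conditions (a$_k$), the rotation number of $f|\G$ is irrational. Suppose that $f^n(z)=z'$ for some $n\neq0$ and interior points $z,z'$ of $I$. For large $k$, the point $f_k^n(z)\in\G_k$ is close to $z'$, and so belongs to $\G_k\cap\Sigma=I$. This contradicts (D4). Hence the interior of $I$ is a wandering interval, and the unique minimal set $K$ of $f|\G$ is a Cantor set disjoint from it. This proves assertion (2).

Let $K'$ be the set of points all of whose neighborhoods meet disks of $\cB_k$ for infinitely many $k$. It is compact and non-empty. It is invariant under $f$, because $f_k$ permutes the disks of $\cB_k$ and $f_k\to f$. By the conditions (b$_k$), it is contained in $K$. Therefore $K'=K$.

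On any compact subset of $\mA\setminus K$ we thus have $h=h_k$ for all large $k$. This proves assertion (3). \qed

\section{The smooth Schweitzer plug}\label{sec-schweitzer}

Let $f$, $h$, $K$, $f_k$ and $h_k$ be as in Section~\ref{sec-curve}, with all the maps $f_k$ and $f$ close to the identity in the $C^1$-topology.

\subsection{Construction of the plug}

Let $\beta\colon[0,1]\to[0,1]$ be smooth, equal to $0$ on $[0,1/4]$ and equal to $1$ near $1$. The maps $f^{(t)}=\id+\beta(t)(f-\id)$ form an isotopy, generated by a time-dependent vector field $\xi_t$. On $\mA\times\mT$, define
$$
\cX_0=\partial_t+\xi_t\ ,\qquad \whh(z,t)=h\big((f^{(t)})^{-1}(z)\big)\ .
$$
The return map of $\cX_0$ to $t=0$ is $f$. The function $\whh$ is continuous and constant along the orbits of $\cX_0$. It is a smooth submersion away from the union $\cK$ of the orbits through $K$, which is a Denjoy continuum.

Let $D$ be the torus with coordinates $(\theta,t)$, from which we remove an open round disk whose closure lies in ${\rm int}(I)\times(0,1/4)$. Set $P=D\times[-2,2]$, where $y$ is the last coordinate. Then $\cK$ lies in the interior of $P$. By \eqref{eq-product}, we have $\whh=y$ near $\partial P$.

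Choose smooth functions $\rho_j\colon P\to[0,1]$, for $j\geq0$, with compact supports disjoint from $\cK$, which have no common zero in $P\setminus\cK$. We require that $\rho_0=1$, and $\rho_j=0$ for all $j\geq1$, on one neighborhood of $\partial P$. Set $c_0=1$, and choose $c_j>0$ decreasing so fast that
\begin{equation}\label{eq-drift}
W=\sum_{j\geq0}c_j\,\rho_j\,\nabla\whh
\end{equation}
converges in the $C^\infty$-topology. Let $a\geq0$ be a smooth function which equals $1$ near $\cK$ and $0$ near $\partial P$. Define
$$
\cX=a\,\cX_0+W\ .
$$

\begin{prop}\label{prop-semiplug}
The pair $(P,\cX)$ is a smooth semi-plug, and $\cK$ is the set of points whose full orbit is contained in $P$.
\end{prop}

\proof
We have $\cX=\cX_0$ on $\cK$, and $\cX=\partial_y$ near $\partial P$. On $P\setminus\cK$ we have $\cX\whh=W\whh>0$. Thus $\cX$ is non-singular, $\cK$ is invariant, and $\whh$ is strictly increasing along every other orbit.

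If a full orbit lies in $P$, then $\whh$ is constant on each of its two limit sets, so they are contained in $\cK$. Since $\whh=0$ on $\cK$, the function $\whh$ vanishes along the orbit, which therefore lies in $\cK$.

Suppose that no entry point is trapped. By compactness and transversality, the orbits of the entry points then form a subset of $P$ which is both open and closed. It is all of $P$, which is impossible as it does not meet $\cK$. This proves (P3), and (P4) holds because $D$ is a punctured torus.
\endproof

\subsection{Proof of Theorem~\ref{thm-main2}}

Let $\mP$ be the concatenation of $P$ with its mirror image. An orbit which leaves the lower half never returns to it. Hence the minimal sets of $\mP$ are $\cK$ and its mirror image, and each is isolated by the half which contains it. This proves (1). The last assertion of the theorem follows from Lemma~\ref{lem-insert}.

For (2) and (3) it suffices to perturb the lower half, and to make the mirror perturbation in the upper half. Let $\cX_{0,k}$ and $\whh_k$ be obtained from $f_k$ and $h_k$ in the same way as $\cX_0$ and $\whh$. Then $\cX_{0,k}\to\cX_0$, and $\whh_k\to\whh$ smoothly on compact subsets of $P\setminus\cK$. Each $\whh_k$ is a smooth submersion on all of $P$, and equals $y$ near $\partial P$.

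Let $W_m$ be the sum of the terms of \eqref{eq-drift} with $j\leq m$, and set
$$
\cX_{m,k}=a\,\cX_{0,k}+W_m\ .
$$
These fields approximate $\cX$ when $m$ and $k$ are large. Fix $m$. For large $k$ we have $\langle\nabla\whh,\nabla\whh_k\rangle>0$ on the supports of $\rho_0,\ldots,\rho_m$. Then for every $\e>0$, the field
$$
\cX_{m,k}+\e(1-\rho_0)\nabla\whh_k
$$
has positive derivative on $\whh_k$ at every point of $P$. All of its orbits traverse $P$, which proves (2).

For large $k$, the disks of $\cB_k$ lie in any prescribed neighborhood of $K$. Their $\cX_{0,k}$-orbits then lie in the region where $a=1$ and $W_m=0$. Thus $\cX_{m,k}$ has a transverse disk on which its first return map is the identity. Every $C^\infty$-neighborhood of the identity of a disk contains compactly supported diffeomorphisms with positive entropy; see for example \cite{BergerTuraev2019}. Realizing one of them as the return map proves (3). \qed

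\subsection{Proof of Corollary~\ref{cor-lox}}

As in \eqref{eq-drift}, choose a smooth vector field $W$ on $\mA$ which vanishes on $K$, satisfies $Wh>0$ on $\mA\setminus K$, and equals $\partial_y$ for $|y|\geq 1$. Set $g=\Phi_W^1\circ f$. Then $g=f$ on $K$, and $h\circ g>h$ on $\mA\setminus K$. Hence $g$ has no periodic point.

In the coordinate $\zeta=\exp(y+2\pi i\theta)$, we have $g(\zeta)=e\zeta$ near $0$ and near $\infty$. So $g$ extends to a smooth diffeomorphism of the sphere, with a hyperbolic source at $0$ and a hyperbolic sink at $\infty$.

Let $z$ be an interior point of $I$. Then $h(g^{-1}(z))<0<h(g(z))$. Any limit point in $\mA$ of the orbit of $z$ would lie in $K$, where $h=0$, and this is impossible since $h$ increases along the orbit. Thus the orbit of $z$ runs from $0$ to $\infty$. \qed

\section{Wandering domains on the torus}\label{sec-torus}

On the torus the results of Section~\ref{sec-passage} are not needed. The two coordinates take turns, and a slow passage in one of them is used to prescribe the dynamics in the other. We construct the lift of $f$ together with the deck transformations, as an action of $\mZ^3$ on the plane.

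\subsection{Normal forms}

Let $t_1,t_2,t_3$ be the standard basis of $\mZ^3$, and fix a small open square $U\subset\mR^2$ centered at the origin.

\begin{defn}\label{def-normal}
A smooth action of $\mZ^3$ on $\mR^2$ is in \emph{normal form} if it is equipped with a basis $(A,B,F)$ of $\mZ^3$, global smooth coordinates $(x,y)$, and closed intervals $I,J\subset(-1,1)$, such that:
\begin{itemize}
\item[(N1)] $A(x,y)=(x+1,y)$ and $B(x,y)=(x,y+1)$;
\item[(N2)] $F$ is the time-one map of $v(x)\,\partial_x$, where $v\geq0$ is smooth, $1$-periodic, and vanishes on some interval;
\item[(N3)] $U\subset\{x\in I,\ y\in J\}$, where $|J|<1$, the function $v$ is positive on $I$, and $\int_I dx/v<1$;
\item[(N4)] $F$ is not in the span of $t_1$ and $t_2$.
\end{itemize}
\end{defn}

Given a normal form, let $\rho\colon\mZ^3\to\mR^2$ be the homomorphism with $\rho(t_1)=(1,0)$, $\rho(t_2)=(0,1)$ and $\rho(F)=0$. Set
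$$
a=\rho(A)\ ,\qquad b=\rho(B)\ ,\qquad \pi=x\,a+y\,b\ \colon\ \mR^2\to\mR^2\ .
$$
Since $v$ has zeros, every power of $F$ changes $x$ by less than $1$. Hence for all $g\in\mZ^3$ and $z\in\mR^2$,
\begin{equation}\label{eq-almost}
|\pi(gz)-\pi(z)-\rho(g)|\leq|a|\ ,\qquad\text{and}\qquad {\rm diam}\,\pi(U)\leq|a|+|b|\ .
\end{equation}

\begin{prop}\label{prop-torusstep}
Every action in normal form is the limit of a sequence of actions in normal form, in the following sense. The maps representing each $g\in\mZ^3$ converge smoothly on compact sets, and the data $\rho',a',b',\pi'$ of the approximating actions satisfy
$$
\rho'\to\rho\ ,\qquad a'\to b\ ,\qquad b'\to0\ .
$$
Moreover, on any given compact set, eventually $|\pi'-\pi|\leq 3(|a|+|b|)$.
\end{prop}

\proof
Since $|J|<1$, there is a smooth $1$-periodic function $w\geq0$ which equals $2$ on $J$ and vanishes on some interval. Choose a smooth $1$-periodic function $\beta$, supported in the zero set of $v$, with $\int_0^1\beta=1$. For $\e>0$, set
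$$
V=(v(x)+\e)\,\partial_x+\e\,\beta(x)\,w(y)\,\partial_y\ ,\qquad n=\int_0^1\frac{dx}{v(x)+\e}\ .
$$
Let $\e\to0$ along values for which $n$ is an integer, so that $n\to\infty$. Define a new action by keeping $A$ and $B$, and letting $F$ act by $\Phi_V^1$. These maps commute, and the new actions converge to the old one.

Fix $x_0\in I$, and define global coordinates $(u,s)$ by $(x,y)=\Phi_V^s(x_0,u)$. Along an orbit of $V$ we have $dy/dx=\beta(x)w(y)$. Hence $\Phi_V^n(x_0,u)=(x_0+1,\Phi_w^1(u))$, where $\Phi_w$ is the flow of $w$ on the line. In the new action we therefore have
$$
B(u,s)=(u+1,s)\ ,\qquad F(u,s)=(u,s+1)\ ,\qquad F^nA^{-1}(u,s)=(\Phi_w^1(u),s)\ .
$$
Thus (N1) and (N2) hold for the basis $(A',B',F')=(B,F,F^nA^{-1})$, the coordinates $(x',y')=(u,s)$, and the function $v'=w$.

Over $I$ we have $\beta=0$, so $u=y$ there, and $s$ ranges over an interval $J'$ which contains $0$ and has length $\int_I dx/(v+\e)<1$. Also $\int_J du/w<1$. So (N3) holds with $I'=J$.

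The line in $\mR^3$ spanned by $F'$ converges to the line spanned by $F$. Hence (N4) holds for large $n$, and $\rho'\to\rho$. It follows that $a'=\rho'(B)\to b$ and $b'=\rho'(F)=\rho'(A)/n\to0$.

Finally, $\pi'=(s/n)\,\rho'(A)+u\,\rho'(B)$. The coordinate $x$ increases by $1$ when $s$ increases by $n$, so $|s/n-x|\leq2$. Since $w$ has zeros, $|u-y|<1$. As $\rho'\to\rho$, this gives the last estimate.
\endproof

\subsection{Proof of Theorem~\ref{thm-main3}}

Start with the action in which $t_1$ and $t_2$ are the unit translations and $t_3$ is as in (N2), with $v=2$ near the origin. It is in normal form if $U$ is small. Apply Proposition~\ref{prop-torusstep} repeatedly to obtain actions with data $\rho_k$, $a_k$, $b_k$ and $\pi_k$.

At step $k$ we require that $|b_{k+1}|\leq2^{-k}$ and $|a_{k+1}-b_k|\leq2^{-k}$, so that $\sum_k(|a_k|+|b_k|)<\infty$. We also require that $|\rho_{k+1}(t_3)-\rho_k(t_3)|\leq2^{-k}$, and that on $[-k,k]^2$:
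\begin{itemize}
\item the maps representing $t_1^{\pm1}$, $t_2^{\pm1}$ and $t_3^{\pm1}$ change by less than $2^{-k}$ in the $C^k$-norm;
\item $|\pi_{k+1}-\pi_k|\leq3(|a_k|+|b_k|)$.
\end{itemize}
The actions then converge to a smooth action of $\mZ^3$ by orientation preserving diffeomorphisms. The $\rho_k$ converge to a homomorphism $\rho$, and the $\pi_k$ converge locally uniformly to a continuous map $\pi$. By \eqref{eq-almost},
\begin{equation}\label{eq-semiconj}
\pi(gz)=\pi(z)+\rho(g)\ ,\qquad\text{and $\pi$ is constant on $U$.}
\end{equation}

The group $\rho_k(\mZ^3)$ is the lattice generated by $a_k$ and $b_k$. Hence finitely many of its elements come within $|a_k|+|b_k|$ of every point of the unit square. We make the later changes of $\rho_k$ so small that these elements move by less than $2^{-k}$. Then $\rho(\mZ^3)=\mZ^2+\mZ\alpha$ is dense in $\mR^2$, where $\alpha=\rho(t_3)$. Thus the translation $R_\alpha$ of $\mT^2$ is minimal.

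By \eqref{eq-semiconj}, the subgroup generated by $t_1$ and $t_2$ acts freely and properly discontinuously. The quotient is a smooth orientable surface with fundamental group $\mZ^2$, and so is a torus. Identify it with $\mT^2$ by a diffeomorphism which is the identity on $\mZ^2$. Then $t_3$ induces a smooth diffeomorphism $f$ of $\mT^2$, and $\pi$ induces a map homotopic to the identity with $\pi\circ f=R_\alpha\circ\pi$.

The iterates of the image of $U$ are sent by $\pi$ to distinct points of an orbit of $R_\alpha$, so they are pairwise disjoint. \qed

\begin{remark}
We do not assert that the diameters of the iterates of $U$ tend to zero, nor that $\pi$ has only countably many non-trivial fibers. Whether a smooth example can have these further properties is not settled here.
\end{remark}

\end{document}
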